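\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand\bR{\mathbb R}
\newcommand\bS{\mathbb S}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cL{\mathcal L}
\newcommand\cT{\mathcal T}
\newcommand\cK{\mathcal K}
\newcommand\cZ{\mathcal Z}
\newcommand\cE{\mathcal E}
\newcommand\bp{\mathbf p}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Optimal rate of approximation]{On the optimal rate of approximating value functions and viscosity solutions by functions with bounded second derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

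\begin{abstract}
We prove that Krylov's approximations of the value function of a uniformly nondegenerate stochastic differential game converge at the rate $K^{-1-\eps}$ rather than $K^{-1}$. For general uniformly elliptic equations which are H\"older continuous in $x$ with exponent $\gamma\in[1/2,1]$, the rate is $K^{1-2\gamma-\eps}$. Here $\eps>0$ depends only on the dimension and the ellipticity constant.

For each such $\gamma$ we show that $\eps$ cannot be replaced by a universal positive number. For each $\gamma<1/2$ we construct a Dirichlet problem with two viscosity solutions.
\end{abstract}

\maketitle

\section{Introduction}

Take a uniformly nondegenerate stochastic differential game and offer one player additional controls at the price $K$ per unit time. For a suitable choice of these controls the new value function has second derivatives of size at most $NK$. Krylov \cite[Theorem 2.4]{K1} proved that, in the whole space and for Lipschitz coefficients, it differs from the original value function by at most $N/K$. We improve this bound to $NK^{-1-\eps}$. We also find, for every H\"older class of coefficients, the best exponent that holds in all dimensions and for all ellipticity constants.

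The bound $N/K$ was conjectured in \cite{K2} for general fully nonlinear equations in $C^2$ domains. In \cite{K3} it was proved for Isaacs equations with Lipschitz coefficients, $C^3$ domains and $C^3$ boundary data, with an extra factor comparable to the distance to the boundary. The proofs in \cite{K1,K3} are probabilistic, and Remark 2.4 of \cite{K1} asks for an analytic one. For Isaacs equations with H\"older coefficients, \cite{K4} gives the rate $K^{-\xi}$ with some small $\xi>0$. These are the best earlier rates known to us. Our argument is analytic, and Theorem \ref{th1} contains the conjecture of \cite{K2} in its full generality.

The question of the rate is tied to that of uniqueness. Ishii and Lions \cite{IL} proved uniqueness of viscosity solutions for H\"older exponents $\gamma>1/2$. Trudinger \cite{Tr} went below $1/2$ by an amount depending on the dimension and the ellipticity; see also \cite{JS,K4}. For measurable coefficients uniqueness fails, by the example of Nadirashvili \cite{Na}. We show that it fails for every $\gamma<1/2$. We know of no earlier example with continuous dependence on $x$ in the class considered here.

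Several ingredients are borrowed. The upper bound combines Bernstein's use of $|Dv|^2$, the lower bounds for Green's measures due to Evans \cite{Ev} and Fabes and Stroock \cite{FSt}, and the covering argument of Gehring \cite{Ge}. Finding an equation for a function whose Hessians have indefinite differences is the method of Nadirashvili and Vl\u adu\c t; see \cite{NV}. Chu \cite{Ch} inserted infinitely many localized profiles into a harmonic cubic to obtain $C^{1,1}$ solutions with large singular sets, and defined the operator by an infimum as in \eqref{F} below. Our profiles are fast oscillations, a device going back to Nash \cite{Nash}. For a recent oscillatory construction for linear equations see \cite{LST}.

The results are stated in Section \ref{s2}. Section \ref{s3} lists the known facts we use and gives an example for games. Section \ref{s4} is an informal guide to the proofs. The upper bounds are proved in Sections \ref{s5} and \ref{s6}, and their optimality in Sections \ref{s7}--\ref{s9}.

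\section{Main results}\label{s2}

Let $\bS$ be the space of symmetric $d\times d$ matrices with the operator norm $\|\cdot\|$. For $\delta\in(0,1]$ let $\bS_\delta$ consist of the matrices with eigenvalues in $[\delta,\delta^{-1}]$, and put $\cM_\delta(M)=\max_{a\in\bS_\delta}\tr aM$. We write $u=(u',u'')$, where $u'=(u'_0,\dots,u'_d)\in\bR^{d+1}$ and $u''\in\bS$, and set $|u|=|u'|+\|u''\|$. For a function $H(u,x)$ let $H[v](x)=H(v(x),Dv(x),D^2v(x),x)$. Fix $\delta,\gamma\in(0,1]$ and $K_0\ge1$.

\begin{assumption}\label{as}
(i) $H$ is Lipschitz in $u$, and wherever it is differentiable in $u$,
\[
H_{u''}\in\bS_\delta,\qquad |H_{u'_i}|\le\delta^{-1}\ \ (i\ge1),\qquad 0\le-H_{u'_0}\le\delta^{-1}.
\]
(ii) $|H(0,x)|\le K_0$ and $|H(u,x)-H(u,y)|\le K_0|x-y|^\gamma(1+|u|)$ for $x,y\in\bR^d$.

\noindent(iii) $D\subset\bR^d$ is a bounded $C^2$ domain and $\|g\|_{C^{1,1}(\bar D)}\le K_0$.
\end{assumption}

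In \cite{K2} a convex positive homogeneous function $P(u)$ is constructed from $d$ and $\delta$. It satisfies (i) with some $\hat\delta=\hat\delta(d,\delta)\le\delta$ in place of $\delta$, has $P_{u'_0}\le-\hat\delta$, and
\begin{equation}\label{P}
P(u)\ge \tr au''+\sum_{i\ge1}b_iu'_i-cu'_0\qquad(a\in\bS_\delta,\ |b_i|\le\delta^{-1},\ \delta\le c\le\delta^{-1}).
\end{equation}
By Theorem 1.1 of \cite{K2}, for $K\ge0$ the problem
\begin{equation}\label{cut}
\max(H[v_K],P[v_K]-K)=0\ \text{ a.e. in }D,\qquad v_K=g\ \text{ on }\partial D,
\end{equation}
has a unique solution in $C^{0,1}(\bar D)\cap C^{1,1}_{\rm loc}(D)$. It satisfies $\dist(\cdot,\partial D)\|D^2v_K\|\le N(1+K)$ and $\|v_K\|_{W^2_p(D)}\le N_p(1+K)$ for all $p<\infty$. We compare it with the viscosity solutions of
\begin{equation}\label{eq}
H[v]=0\ \text{ in }D,\qquad v=g\ \text{ on }\partial D.
\end{equation}
Viscosity sub- and supersolutions are taken continuous in $\bar D$.

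\begin{theorem}\label{th1}
Let Assumption \ref{as} hold with $\gamma\in[1/2,1]$. Then \eqref{eq} has a unique viscosity solution $v$, and
\[
0\le v_K-v\le NK^{1-2\gamma-\eps}\quad\text{in }D\quad\text{for all }K\ge1,
\]
where $\eps=\eps(d,\delta)>0$ and $N=N(d,\delta,K_0,D)$.
\end{theorem}

Next consider the games in $\bR^d$ from Section 2 of \cite{K1}. The maximizing player has disjoint control sets $A_1,A_2$, and the opponent has the control set $B$. The data $(\sigma,b,c,f)^{\alpha\beta}(x)$ are continuous in the controls as in \cite{K1}, and independent of $\beta$ if $\alpha\in A_2$.

\begin{assumption}\label{as2}
The data are bounded by $K_0$ and Lipschitz in $x$ with constant $K_0$. Moreover $a:=\sigma\sigma^*/2\in\bS_\delta$, $|b|\le\delta^{-1}$ and $\delta\le c\le\delta^{-1}$.
\end{assumption}

The state obeys $dx_t=\sigma\,dw_t+b\,dt$, and the payoff is $E\int_0^\infty f\exp(-\int_0^tc\,ds)\,dt$. Let $V$ be the value when $\alpha$ is restricted to $A_1$. Let $V_K$ be the value when $\alpha\in A_1\cup A_2$ and $f$ is replaced by $f-KI_{\alpha\in A_2}$. By dynamic programming \cite{FS,K5}, these are bounded continuous viscosity solutions of $H[V]=0$ and $\max(H[V_K],H_2[V_K]-K)=0$, where
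\[
H[u]=\sup_{\alpha\in A_1}\inf_{\beta\in B}\big[a_{ij}D_{ij}u+b_iD_iu-cu+f\big]^{\alpha\beta}
\]
and $H_2$ is the same expression with $A_2$ in place of $A_1$.

\begin{theorem}\label{th2}
Under Assumption \ref{as2}, $0\le V_K-V\le NK^{-1-\eps}$ in $\bR^d$ for all $K\ge1$, where $\eps=\eps(d,\delta)>0$ and $N=N(d,\delta,K_0)$.
\end{theorem}

The last theorem shows that both the exponent $1-2\gamma$ and the range of $\gamma$ in Theorem \ref{th1} are optimal.

\begin{theorem}\label{th3}
Let $\gamma\in(0,1]$ and $\eps>0$. There are $d,\delta,K_0$, a ball $D$, a function $g\in C^3(\bar D)$ and a function $H=H(u'',x)$ which satisfy Assumption \ref{as} and have the following property.

{\rm(i)} If $\gamma\ge1/2$, then $\sup_D(v_K-v)\ge cK^{1-2\gamma-\eps}$ for some $c>0$ and all $K\ge1$.

{\rm(ii)} If $\gamma<1/2$, then \eqref{eq} has two different viscosity solutions.
\end{theorem}

\begin{remark}
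We do not determine the best $\eps(d,\delta)$ for given $d$ and $\delta$. The dimension in Theorem \ref{th3} is large, and we do not claim that its operators come from games with bounded running costs. For games, optimality of the exponent is shown in Example \ref{ex}.
\end{remark}

\section{Known facts and an example}\label{s3}

Suppose $F$ satisfies Assumption \ref{as}(i) with $\hat\delta$. For $u,w\in W^2_p$ we have $F[u]-F[w]=\cL(u-w)$, where
\begin{equation}\label{L}
\cL=a_{ij}D_{ij}+b_iD_i-c,\qquad a\in\bS_{\hat\delta},\quad|b_i|\le\hat\delta^{-1},\quad0\le c\le\hat\delta^{-1},
\end{equation}
with measurable coefficients. We use Aleksandrov's estimate for such operators and the following three facts, in which $p>d$.

\smallskip
(F1) If $F$ is continuous, then $W^2_p$ sub- and supersolutions of $F=0$ are viscosity sub- and supersolutions. The comparison principle holds in bounded domains when one of the two functions is in $W^2_p$. See \cite[Section 2]{CCKS}.

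\smallskip
(F2) There are $\varkappa\in(0,1/2]$ and $\theta\in(0,\hat\delta/2]$, depending only on $d,\hat\delta$, with the following property. Let $F_0$ be Lipschitz on $\bS$ with gradient in $\bS_{\hat\delta}$ and $F_0(0)=0$. Let $u\in W^2_p(D)$ satisfy
\[
|u|\le C,\qquad|F_0(D^2u)|\le\theta\|D^2u\|+C(1+|Du|)\quad\text{in }D\cap B_{2r}(x),
\]
and $u=g$ on $\partial D\cap B_{2r}(x)$. Then the $C^{1+\varkappa}(D\cap B_r(x))$ norm of $u$ is bounded in terms of $d,\hat\delta,C,r$ and, if the ball meets $\partial D$, of $\|g\|_{C^{1,1}}$ and the local $C^2$ character of $\partial D$. This is Caffarelli's estimate \cite{Ca} for operators of small oscillation in $x$, in the form given in \cite{Sw,Wi,No}.

\smallskip
(F3) Put $\cM^-(M)=-\cM_{\hat\delta}(-M)$. Let $E\subset B_1$ have measure at least $\nu>0$. Then the problem $\cM^-(D^2z)=-I_E$ in $B_{20}$, $z=0$ on $\partial B_{20}$, has a solution belonging to all $W^2_p$, with $\|z\|_{C^1}\le N(d,\hat\delta)$ \cite{Wi}. Moreover $z\ge c(d,\hat\delta,\nu)>0$ in $B_{10}$ \cite{Ev,FSt}.

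\smallskip
Since $|\max(H(0,x),-K)|\le K_0$, the functions $v_K$ are uniformly bounded. Freezing $x$ in small balls and using (F2), we get
\begin{equation}\label{C1}
\|v_K\|_{C^{1+\varkappa}(D)}\le N.
\end{equation}
Here $N$ is independent of $K$, and also of $\gamma$ when $\gamma\ge1/2$. The $v_K$ decrease in $K$. Hence they converge uniformly, and by stability \emph{their limit is a viscosity solution of \eqref{eq} for every $\gamma>0$}.

\begin{example}\label{ex}
The number $\eps$ in Theorem \ref{th2} cannot be independent of $\delta$, already for $d=5$. By \cite{NV}, for each $s\in(0,1)$ there is a nonzero odd function $w$ on $\bR^5$, smooth off the origin and homogeneous of degree $1+s$, which solves a uniformly elliptic equation involving only $D^2w$. Hence, for small $\delta$,
\[
\cM_\delta(D^2w(x)-D^2w(y))\ge\|D^2w(x)-D^2w(y)\|\qquad(x,y\ne0).
\]
The function $F(M)=\inf_{y\ne0}\cM_\delta(M-D^2w(y))$ is then finite and positive homogeneous, and $F(D^2w)=0$.

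Let $C_\alpha=\{a\in\bS_\delta:\tr a\alpha\ge F(\alpha)\}$ for $\alpha\in\bS$. For $t\in[0,1]$ we have $\cM_\delta(t\alpha-(1-t)M)\ge tF(\alpha)-(1-t)F(M)$. So the minimax theorem gives $a\in C_\alpha$ with $\tr aM\le F(M)$. It follows that $F(M)=\sup_{\alpha\in A_1}\inf_{\beta\in\bS_\delta}\tr a^{\alpha\beta}M$, where $A_1$ is a countable dense subset of $\bS$ with the discrete metric and $a^{\alpha\beta}$ is the Euclidean projection of $\beta$ on $C_\alpha$.

Take $\zeta\in C_0^\infty$ equal to $1$ near $0$. On $A_1$ put $b=0$, $c=1$ and $f=\zeta w-F(D^2(\zeta w))$; this $f$ is Lipschitz. Choose $A_2$ so that $H_2[u]=\cM_\delta(D^2u)-u$. No $C^2$ function touches $w$ at $0$, so $\zeta w$ is a bounded viscosity solution of $H=0$. Such solutions are unique (see the end of Section \ref{s6}), and thus $V=\zeta w$.

For small $r$ there is a ball of radius $r$ on which $\cM_\delta(D^2V)\ge cr^{s-1}$. On the other hand $V_K\ge V$, and $\cM_\delta(D^2V_K)\le K+N$ in the viscosity sense. Let $r^{s-1}$ be a large multiple of $K$. Comparison with a paraboloid gives $V_K-V\ge cr^{1+s}=c'K^{-(1+s)/(1-s)}$ at the center of the ball.
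\end{example}

\section{Some underlying ideas}\label{s4}

Nothing in this section is used in the proofs. Formally, $-\partial_Kv_K$ is the expected time which the optimal diffusion spends in the set where $P[v_K]=K$. On this set $\|D^2v_K\|\ge cK$. Along the diffusion $Dv_K$ is nearly a bounded martingale, so $\|D^2v_K\|^2$ has bounded integral with respect to the Green's measure. This gives $-\partial_Kv_K\le NK^{-2}$ and the rate $1/K$. The localized form of this bound improves itself, as in Gehring's lemma, to a power $q>2$. Since the optimal diffusion is not well defined, we replace each use of It\^o's formula by an explicit deformation of $v_K$.

For the lower bounds we need a solution whose gradient oscillates at all scales on a set of almost full dimension. A matrix is indefinite as soon as one of its principal submatrices is. So, if one block of the Hessian has indefinite differences and determines the point, we may add fast oscillations in all the other variables. At the next scale another block takes over this role. Hessians of the resulting function vary so quickly that an operator depending on $x$ in a H\"older way can have a prescribed linearization along them. We choose the linearization so that the maximum principle fails, or nearly fails.

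\section{Deforming solutions and perturbing equations}\label{s5}

In this section $\gamma\ge1/2$, and we assume in addition that for some $L\ge1$
\begin{equation}\label{Lip}
|H(u,x)-H(u,y)|\le L|x-y|(1+|u|).
\end{equation}
Constants $N$ depend only on $d,\delta,K_0,D$, never on $K$ or $L$. Fix $K\ge1$ and write
\[
F=\max(H,P-K),\quad v=v_K,\quad M=D^2v,\quad h=\|M\|,\quad\varrho=\min(\dist(\cdot,\partial D),L^{-1}).
\]
A \emph{test pair} consists of a smooth function $\Phi(x,p)\ge0$ on $\bR^{2d}$ and a function $\phi(x)\ge0$ belonging to all $W^2_r$, $r<\infty$, both vanishing for $x$ outside a compact subset of $D$. Put
\[
\cN\Phi=\cM^-(\Phi_{xx}+\Phi_{xp}M+M\Phi_{px}+M\Phi_{pp}M)-N_1\big(|\Phi|+|\Phi_x|+L(1+h)|\Phi_p|\big),
\]
with $\Phi$ and its derivatives evaluated at $(x,Dv(x))$. The same formula defines $\cN\phi$. The operator $\cN$ is superadditive and positive homogeneous.

\begin{lemma}\label{deform}
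One can choose $N_1=N_1(d,\delta,K_0,D)$ so that the following holds. For each test pair and small $t>0$ there is $w_t$, equal to $v$ near $\partial D$, with
\[
w_t\ge v-O(t^2),\qquad F[w_t]\ge t(\cN\Phi+\cN\phi-e_t).
\]
Here $e_t\to0$ in $L_d(D)$ and $w_t\to v$ in every $W^2_r(D)$, $r<\infty$, as $t\downarrow0$.
\end{lemma}

\begin{proof}
The terms $O(t^2)$ are uniform in $x$ and may depend on $v$ and the pair. Define $p=p_t(x)$, $y=y_t(x)$ and $w$ by
\[
p=Dv(x)+t\Phi_x(x,p),\quad y=x-t\Phi_p(x,p),\quad w(y)=v(x)+\langle p,y-x\rangle+t\Phi(x,p).
\]
By the implicit function theorem $p$ is a smooth function of $(t,x,Dv(x))$. Since $v\in C^{1,1}_{\rm loc}$, the map $y_t$ is a bi-Lipschitz homeomorphism of $D$, equal to the identity near $\partial D$. Differentiation gives $Dw(y)=p$. Consequently, almost everywhere,
\begin{gather*}
w(y)=v(x)+t(\Phi-\langle Dv,\Phi_p\rangle)+O(t^2)=v(y)+t\Phi+O(t^2),\\
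Dw(y)=Dv(x)+t\Phi_x+O(t^2),\\
D^2w(y)=Dp_t(Dy_t)^{-1}=M+t(\Phi_{xx}+\Phi_{xp}M+M\Phi_{px}+M\Phi_{pp}M)+O(t^2).
\end{gather*}
From $F[v](x)=0$, \eqref{Lip} and \eqref{C1} we obtain $F[w](y)\ge t\,\cN\Phi(x)-O(t^2)$ for a suitable $N_1$. Set $w_t=w+t\phi$, so that $F[w_t]\ge F[w]+t\,\cN\phi$. Finally, $f\circ y_t^{-1}\to f$ in $L_r$ for every $f\in L_r$. This gives both convergence statements.
\end{proof}

\begin{lemma}\label{ball}
There are $\nu\in(0,1)$ and $N_2$, depending only on $d,\delta$, and there is $N_3=N_3(d,\delta,K_0,D)\ge1$ with the following property. Put $\lambda_0=N_3\varrho^{\varkappa-1}$. Let $Dv$ be differentiable at $x_0$, and let $\lambda_0(x_0)<\lambda<h(x_0)$. Then for some $r\le\varrho(x_0)/30$ and some test pair
\[
\cN\Phi+\cN\phi\ge h^2I_{B_{5r}(x_0)}-N_2\lambda^2I_{B_r(x_0)\cap\{h\ge\nu\lambda\}}.
\]
\end{lemma}

\begin{proof}
Let $x_0=0$ and $\omega(r)=\max_{\bar B_r}|Dv-Dv(0)|$. For small $r$ we have $\omega(r)>\lambda r$. Take the largest $r\le\varrho(0)$ with $\omega(r)\ge\lambda r$. By \eqref{C1},
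\[
r^{1-\varkappa}\le N/\lambda\le(N/N_3)\varrho(0)^{1-\varkappa}.
\]
So by taking $N_3$ large we make $r/\varrho(0)$, $Lr$ and $1/\lambda$ as small as we wish. In particular $30r\le\varrho(0)$, $\omega(r)=\lambda r$ and $\omega(10r)\le10\lambda r$. In this proof $C$ and $c$ denote positive constants depending only on $d,\delta$.

\emph{Step 1.} Put $W(y)=\lambda^{-1}r^{-2}(v(ry)-v(0)-r\langle Dv(0),y\rangle)$. We claim that
\[
E=B_1\cap\{\|D^2W\|\ge\nu\}
\]
has measure at least $\nu$, for some $\nu=\nu(d,\delta)>0$.

We have $|DW|\le10$ in $B_{10}$, $DW(0)=0$ and $\max_{\bar B_1}|DW|=1$. With $F_0(X)=\lambda^{-1}(F(0,\lambda X,0)-F(0,0,0))$ the equation gives, in $B_{10}$,
\[
|F_0(D^2W)|\le10Lr\|D^2W\|+N/\lambda\le\theta\|D^2W\|+1.
\]
Hence $\|W\|_{C^{1+\varkappa}(B_1)}\le C$ by (F2), and $|a_{ij}D_{ij}W|\le1$ for some measurable $a$ with values in $\bS_{\hat\delta/2}$.

If the claim fails, there are functions $W_k$ with these properties such that $D^2W_k\to0$ in measure on $B_1$ and $W_k\to W_\infty$ in $C^1(\bar B_1)$. The limit is not affine. After a change of sign we may assume that it is not convex. Then there is a quadratic polynomial $\varphi$, whose Hessian has a negative eigenvalue, such that $W_\infty-\varphi$ has a strict local maximum. By Aleksandrov's estimate near that point, the upper contact sets of $W_k-\varphi$ have measure bounded away from zero. On these sets $D^2W_k\le D^2\varphi$, which contradicts the convergence in measure.

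\emph{Step 2.} Take a standard cutoff $\zeta\in C_0^\infty(B_{10r})$ equal to $1$ on $B_{5r}$, and let $\Phi=\zeta^2(x)|p-Dv(0)|^2$. At $p=Dv(x)$ we have $\Phi_{pp}=2\zeta^2I$ and
\[
|\Phi_{xp}|\le C\zeta\lambda,\quad|\Phi_{xx}|\le C\lambda^2,\quad|\Phi|+|\Phi_x|\le C\lambda^2r,\quad|\Phi_p|\le C\zeta^2\lambda r.
\]
We may assume $N_1Lr\le1$. Young's inequality then gives
\[
\cN\Phi\ge\hat\delta h^2I_{B_{5r}}-C\lambda^2I_{B_{10r}}.
\]

\emph{Step 3.} Take $z$ from (F3), with $z\ge3c_0$ in $B_{10}$, and put $z_1=z-c_0(1-|y|^2/400)$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,c_0]$ and $\chi'=1$ on $[2c_0,\infty)$. The function $\phi(x)=r^2\chi(z_1(x/r))$ has compact support in $B_{20r}$. Writing $\chi'$ for $\chi'(z_1(x/r))$ and using $\chi(t)\le t\chi'(t)$, we get
\[
\cM^-(D^2\phi)\ge\chi'\,(2c-I_{rE}),\qquad|\phi|+|D\phi|\le Cr\chi'.
\]
As $N_1r$ is small, $\cN\phi\ge cI_{B_{10r}}-I_{rE}$. The pair $(\hat\delta^{-1}\Phi,C\lambda^2\phi)$ with large $C$ has the required property.
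\end{proof}

\begin{lemma}\label{gehring}
There is $q=q(d,\delta)\in(2,3]$ with $q(1-\varkappa)<2$ such that for every $\eta>0$ some test pair satisfies
\[
\cN\Phi+\cN\phi\ge h^q-N\lambda_0^q-e,\qquad\|e\|_{L_d(D)}\le\eta.
\]
The constant $N$ is independent of $\eta$.
\end{lemma}

\begin{proof}
For each $\lambda=2,4,8,\dots$, Vitali's lemma selects disjoint balls $B_{\lambda,i}$ from Lemma \ref{ball} such that the balls $5B_{\lambda,i}$ cover almost all of $\{\lambda_0<\lambda<h\}$. Multiply the corresponding test pairs by $\lambda^{q-2}$ and add finitely many of them. The sum satisfies
\[
\cN\Phi+\cN\phi\ge h^2\sum\lambda^{q-2}I_{5B_{\lambda,i}}-N_2\sum_{\lambda\le h/\nu}\lambda^q\ge h^2\sum\lambda^{q-2}I_{5B_{\lambda,i}}-N_4h^q,
\]
where $N_4=2N_2\nu^{-3}$ does not depend on $q\in(2,3]$.

Fix an integer $J\ge2N_4+2$, and then $q\in(2,2+1/J]$ with $q(1-\varkappa)<2$. If $h>2^J\lambda_0$, the $J$ dyadic numbers $\lambda\in[2^{-J}h,h)$ exceed $\lambda_0$ and satisfy $\lambda^{q-2}\ge h^{q-2}/2$. So, as the finite family exhausts all the balls, the first term on the right increases to a limit which is at least $(N_4+1)(h^q-2^{Jq}\lambda_0^q)$. Since $h^q\in L_d(D)$, dominated convergence finishes the proof.
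\end{proof}

\begin{theorem}\label{path}
Let $F_s=\max(H_s,P-K_s)$, $s\in[0,1]$, where the $H_s$ satisfy Assumption \ref{as} and \eqref{Lip}, and the $K_s\ge1$ are bounded. Put $\Lambda=L^{1-\varkappa}$ and suppose that
\[
|F_s(u,x)-F_{s'}(u,x)|\le\tau|s-s'|(\Lambda^q+|u|^q).
\]
Then the solutions $u_s$ of $F_s[u_s]=0$ with boundary data $g$ satisfy $|u_1-u_0|\le N\tau\Lambda^q$.
\end{theorem}

\begin{proof}
Put $\beta=q(1-\varkappa)\in(1,2)$. Let $\mathsf d\in C^2(\bar D)$ be comparable to $\min(1,\dist(\cdot,\partial D))$ and equal to the distance near $\partial D$. For all operators \eqref{L} we have $\cL\mathsf d^{2-\beta}\le-N^{-1}\mathsf d^{-\beta}+N$. There is also a smooth bounded $\psi_0\ge0$ with $\cL\psi_0\le-1$ in $D$. Since $\lambda_0^q\le N(\mathsf d^{-\beta}+\Lambda^q)$, a linear combination $\psi$ of these two functions satisfies
\[
0\le\psi\le N\Lambda^q,\qquad\cL\psi\le-\lambda_0^q.
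\]

Fix $s$, and apply Lemmas \ref{gehring} and \ref{deform} to $v=u_s$ with $t=2^q\tau|s'-s|$. Since $w_t\to v$ in $W^2_{qd}$ and $\lambda_0\ge\Lambda\ge1$,
\[
F_{s'}[w_t]\ge F_s[w_t]-2^{-q}t\big(\Lambda^q+|(w_t,Dw_t,D^2w_t)|^q\big)\ge-t(N\lambda_0^q+e+e'_t),
\]
where $e'_t\to0$ in $L_d$. Aleksandrov's estimate for $w_t-u_{s'}-Nt\psi$ yields
\[
u_s-u_{s'}\le Nt\Lambda^q+N't\eta+o(t)\qquad(s'\to s),
\]
with $N'$ independent of $\eta$. The same estimate and the $W^2_{qd}$ bounds show that $u_s(x)$ is Lipschitz in $s$. As $\eta$ is arbitrary, $|\partial_su_s(x)|\le N\tau\Lambda^q$ wherever the derivative exists.
\end{proof}

\begin{remark}\label{balls}
Suppose that $H_{u'_0}\le-\delta$, $g=0$ and $D=B_R$ with $R\ge1$. Then only operators \eqref{L} with $c\ge\hat\delta$ occur. So $|v_K|\le K_0/\hat\delta$, and $\psi_0$ can be taken constant. The other estimates are local, and $N'$ drops out. Hence the constants $N$ do not depend on $R$.
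\end{remark}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{s6}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $v=\lim v_K$. For $t\in(0,1]$ let $H^t$ be the mollification of $H$ in $x$ at scale $t$, and let $v^t_K$ be the corresponding solution of \eqref{cut}. The function $H^t$ satisfies Assumption \ref{as}, and \eqref{Lip} with $L=Nt^{\gamma-1}$. Also $|H^t-H|\le K_0t^\gamma(1+|u|)$.

Apply Theorem \ref{path} to the segment joining $H^t$ and $H^{t/2}$, with $K$ fixed. Since $1+|u|\le2\Lambda^{1-q}(\Lambda^q+|u|^q)$, we get
\[
|v^t_K-v_K^{t/2}|\le Nt^\gamma\Lambda\le Nt^\mu,\qquad\mu:=2\gamma-1+\varkappa(1-\gamma)\ge\varkappa/2.
\]
By Aleksandrov's estimate $v^t_K\to v_K$ as $t\downarrow0$. Hence $|v^t_K-v_K|\le Nt^\mu$.

Next keep $H^t$ fixed and take $K_s=(1+s)K$. Then $|F_s-F_{s'}|\le K|s-s'|$. This difference vanishes unless $P-H^t\ge K$, in which case $K\le N(1+|u|)$. So Theorem \ref{path} applies with $\tau=NK^{1-q}$. With $\beta=q(1-\varkappa)<2$ we obtain
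\[
v_K-v_{2K}\le Nt^\mu+NK^{1-q}t^{-\beta(1-\gamma)}.
\]
Take $t=K^{-2/\beta}$. The last term becomes $NK^{1-2\gamma-(q-2)}$. The quantity $2\mu/\beta-(2\gamma-1)$ is affine in $\gamma$, with value $\varkappa/\beta$ at $\gamma=1/2$ and $2/\beta-1$ at $\gamma=1$. Thus
\[
v_K-v_{2K}\le NK^{1-2\gamma-\eps},\qquad\eps=\min(q-2,\ \varkappa/\beta,\ 2/\beta-1).
\]
Summing over $K,2K,4K,\dots$ gives the asserted estimate.

Uniqueness in this range of $\gamma$ is essentially known, and it also follows from the estimate. By (F1), every viscosity subsolution of \eqref{eq} lies below all $v_K$, hence below $v$. Let $w$ be a viscosity supersolution with $w\ge g$ on $\partial D$. We show that $w\ge v$.

Put $H^{(j)}(u,x)=\min(H(u,x),j-P(-u))$. The result of \cite{K2}, applied to $-H(-u,x)$, gives $w_j\in W^2_p(D)$ with $H^{(j)}[w_j]=0$ and boundary data $g$. Since $H[w_j]\ge0$, we have $w_j\le w$. The functions $H^{(j)}$ satisfy Assumption \ref{as} with $\hat\delta$. Let $\hat P$ be the function $P$ associated with $\hat\delta$. Let $w_{j,K}$ and $\hat v_K$ solve \eqref{cut} for the pairs $(H^{(j)},\hat P)$ and $(H,\hat P)$. By (F1), $\lim_Kw_{j,K}=w_j$. Hence, by what has been proved,
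\[
w_{j,K}\le w+NK^{-\hat\eps},
\]
with $N$ and $\hat\eps>0$ independent of $j$. As $j\to\infty$, Aleksandrov's estimate gives $w_{j,K}\to\hat v_K$, and $\hat v_K\ge v$ by (F1). Letting $K\to\infty$ we get $v\le w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We have $V\le V_K$ and $|V|,|V_K|\le K_0/\delta$, so we may assume $K\ge2K_0$. The function $H$ satisfies Assumption \ref{as}(i),(ii) with $\gamma=1$ and a larger constant in place of $K_0$. By \eqref{P}, $H_2\le P+K_0$. Hence $V_K$ is a viscosity subsolution of the equation in \eqref{cut} with $K-K_0$ in place of $K$.

Let $v^R,v^R_K$ solve \eqref{eq}, \eqref{cut} in $B_R$ with $g=0$. For small $\mu>0$ the function $\psi_R=(K_0/\delta)\cosh(\mu|x|)/\cosh(\mu R)$ satisfies $\cL\psi_R\le0$ for all operators \eqref{L} with $c\ge\hat\delta$. By (F1), Theorem \ref{th1}, Remark \ref{balls} and the comparison just proved,
\[
V_K-\psi_R\le v^R_{K-K_0}\le v^R+NK^{-1-\eps}\le V+\psi_R+NK^{-1-\eps}\quad\text{in }B_R.
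\]
Now let $R\to\infty$.
\end{proof}

The same comparison shows that every bounded continuous viscosity solution of $H=0$ in $\bR^d$ equals $\lim_Rv^R$. This is the uniqueness used in Example \ref{ex}.

\section{A self-similar singular solution}\label{s7}

From now on the notation is independent of that in Sections \ref{s5} and \ref{s6}. Fix $n\ge3$ and put $m=12n$, $d=nm$. Write
\[
\xi=(\xi^1,\dots,\xi^n)=(x,z),\qquad\xi^i\in\bR^m,\quad x=\xi^1.
\]
For $M\in\bS$ let $M^{ii}$ be its diagonal $m\times m$ blocks. Let $Q_r=[-r,r]^d$ and $Q=Q_1$.

We shall choose positive parameters $\eps_1,r_1,r_2,\eta,r_3,\kappa,\ell$ in this order, each small in terms of $d$ and its predecessors. Positive constants $N,c$ depend only on $d$. The symbols $O$ and $o$ refer to $\ell\to0$ with the other parameters fixed. Positive constants $N_*,c_*$ may depend on all the parameters. All these bounds are uniform in the points and generations appearing below.

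Let $\lambda_+(M)$ be the largest eigenvalue of $M$, and let $\iota(M)=\min(\lambda_+(M),\lambda_+(-M))$. Thus $\iota(M)>0$ means that $M$ is indefinite. Both functions are $1$-Lipschitz and do not increase on passing to a principal submatrix. If $\tr M=0$, then $\iota(M)\ge\|M\|/d$.

For $y$ in $\bR^m$ or $\bR^d$ put $\Theta(y)=\sum_i(y_i^2+\eps_0|y|^2)^{1/4}$. Let $|y|=1$, and let $y_j$ be a coordinate of largest modulus. As $\eps_0\to0$, the $j$th term contributes $-\frac14|y_j|^{-3/2}$ to $D_{jj}\Theta$ in the limit, and each other term contributes at most $\eps_0^{1/4}$. So we can fix $\eps_0,c_1>0$, depending only on $d$, such that $B=-D^2\Theta(y)$ is nonzero and satisfies
\[
\max_jB_{jj}\ge c_1\|B\|
\]
for all $y\ne0$. We call symmetric matrices satisfying this inequality \emph{admissible}; the zero matrix is one. If $Z$ has zero diagonal and $B$ is admissible, then $\lambda_+(Z+B)$ is at least $c_1\|B\|$ and at least $\|Z\|/d-\|B\|$. Hence
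\begin{equation}\label{adm}
\lambda_+(Z+B)\ge c(\|Z\|+\|B\|).
\end{equation}

By a \emph{pair block} of an $m\times m$ matrix we mean a principal submatrix with indices $2j-1,2j$. Let $\cZ$ be the space of symmetric $m\times m$ matrices whose pair blocks vanish, with the trace scalar product. Put
\[
p(y)=\sum_{j=1}^{m/3}y_jy_{j+m/3}y_{j+2m/3},\qquad\bp(\xi)=\sum_{i=1}^np(\xi^i).
\]
The map $y\mapsto D^2p(y)$ is linear and injective, with values in $\cZ$. Since $\dim\cZ=m(6n-1)\ge m+1+4(d-m)$, there is a linear isometry
\[
J:\bR\times\bR^{d-m}\times\bR^{3(d-m)}\to\cZ
\]
whose range is orthogonal to that of $D^2p$. Write $q[\,\cdot\,](x)=\frac12\eps_1\langle J(\cdot)x,x\rangle$.

\begin{lemma}\label{S}
For every $\eps_1>0$ there are $S\in C^3(\bR^m)$ and $R>1$ such that, with $A=D^2S(0)$:

{\rm(i)} $S$ does not depend on $y_j$ on the set $\{|y_j|\ge R\}$, for each $j$;

{\rm(ii)} on $[-1,1]^m$ we have $S=\frac12\langle Ay,y\rangle+p+G$, where $G,DG,D^2G$ vanish at $0$ and $|D^3G|\le\eps_1$;

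{\rm(iii)} if $t\in[0,1]$ and $(t,y)\ne(1,0)$, then some pair block of $A-tD^2S(y)$ is indefinite.
\end{lemma}

\begin{proof}
Take a smooth nonincreasing $\beta$ on $\bR$ with $|\beta'|\le1$, equal to $7/2$ near $-\infty$ and to $2$ near $+\infty$. Define $h$ by $rh'/h=\beta(\ln r)$ and $h=r^2$ for large $r$. In polar coordinates on $\bR^2$ let $S_0=(r^2-h(r))\sin2\varphi$. This is a compactly supported $C^3$ function, equal to $2y_1y_2$ near $0$ up to a term homogeneous of degree $7/2$.

The function $k=(1-t)r^2+th$ satisfies $k''>0$ and $k<rk'<4k$. Hence, for $r>0$, the matrix $D^2S_0(0)-tD^2S_0=D^2(k\sin2\varphi)$ has determinant
\[
k''\Big(\frac{k'}r-\frac{4k}{r^2}\Big)\sin^22\varphi-4\Big(\frac{k'}r-\frac k{r^2}\Big)^2\cos^22\varphi<0.
\]
For $r=0$ and $t<1$ this matrix is indefinite as well.

Let $\tilde S=\sum_jS_0(y_{2j-1},y_{2j})+\eps'\zeta p$, where $\zeta\in C_0^\infty$ equals $1$ on $B_1$. In $B_1$ the last term does not affect the pair blocks. Outside $B_1$ some pair of coordinates is bounded away from zero. So, by compactness, $\tilde S$ satisfies (iii) for small $\eps'$. Finally take $S(y)=\tilde S(\theta y)/(\eps'\theta^3)$ with small $\theta$.
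\end{proof}

By (i), (iii) and compactness,
\begin{gather}
c_S:=\inf\{\iota(A-tD^2S(y)):\ t=0\ \text{or}\ |y|_\infty\ge1\}>0,\label{S1}\\
\inf_{t,y}\ \iota\big(A+\eps_1J(r_1,0,0)-tD^2S(y)\big)>0,\label{S2}
\end{gather}
where $t\in[0,1]$. For \eqref{S2} note that $J(r_1,0,0)$ is indefinite and has zero pair blocks.

\subsection*{The building block}
Put $s=\ell\ln(1/\ell)$, $\Gamma=s\mathbb Z\cap[-r_3,r_3]$ and $a=\kappa^3\ell$. Define
\[
T\xi=(\kappa\ell^{1/3}\xi^n,\ell\xi^1,\dots,\ell\xi^{n-1}),\qquad\pi_w(\xi)=(0,w)+T\xi\quad(w\in\Gamma^{d-m}).
\]
Then $T^n=\rho I$ with $\rho=\kappa\ell^{n-2/3}$. Put $\Lambda=a^n\rho^{-2}$, a constant multiple of $\ell^{4/3-n}$. The sets $\pi_w(Q)$ are disjoint and lie in $Q_{2r_3}$. Let
\[
Y(z)=\Big(z,\ \frac s{2\pi}\big(e^{2\pi\mathrm iz_j/s}-1\big)_j\Big)\in\bR^{3(d-m)},\qquad\Sigma(z)=\ell\sum_{i=2}^nS\Big(\frac{\xi^i-[\xi^i]}\ell\Big),
\]
where $[y]$ is a point of $\Gamma^m$ nearest to $y$. By Lemma \ref{S}(i), $\Sigma\in C^3$ for small $\ell$, and $|\Sigma|+|D\Sigma|$ is bounded in terms of $S$. Also $|Y(z)|\le N|z|$, $|DY|\le N$, and $Y(w+z)=(w,0)+Y(z)$ for $w\in\Gamma^{d-m}$.

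On $Q$ define
\[
E(\xi)=\sum_{i<n}G(\xi^i)+a^{-1}q[0,z',Y(z')](x'),\qquad(x',z')=T\xi.
\]
The last term is $O(\ell^{2/3})$ in $C^3(Q)$, and it vanishes at $0$ with its first two derivatives. So $|D^jE|\le N\eps_1|\xi|^{3-j}$ for $j\le3$.

Take $\chi\in C_0^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$, and let $\chi_1=\prod_j\chi(\xi_j/r_1)$. Take a radial $\chi_2\in C_0^\infty(B_{r_2})$ with values in $[0,1]$, equal to $1$ near $0$, such that $|\xi|^j|D^j\chi_2|\le\eta$ for $j=1,2,3$. A slowly varying function of $\ln|\xi|$ will do. Choose $r_3$ so that $\chi_2=1$ on $Q_{2r_3}$. Set
\begin{align*}
W_1&=\bp+(1-\chi_1)E+\chi_1\,q[r_1,z,0](x),\\
W&=W_1+\chi_2\Big(q[0,0,Y(z)](x)-\sum_{i\ge2}p(\xi^i)+\kappa^3\Sigma(z)\Big).
\end{align*}
The function $\Psi=W-\bp-E$ is supported in the interior of $Q_{r_1}$, and we extend it by zero. Moreover
\begin{equation}\label{W1}
|D^3(W_1-\bp)|\le N\eps_1\quad\text{on }Q.
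\end{equation}
On $Q_{2r_3}$ we have $W=p(x)+q[r_1,z,Y(z)](x)+\kappa^3\Sigma(z)$. Substitution gives, for $\xi\in Q$,
\begin{equation}\label{self}
\begin{gathered}
a^{-1}W(\pi_w\xi)=(\bp+E)(\xi)+\tfrac12\langle C_w\xi,\xi\rangle,\\
C_w=\operatorname{diag}\big(A,\dots,A,\ \kappa^{-1}\ell^{-1/3}\eps_1J(r_1,w,(w,0))\big).
\end{gathered}
\end{equation}

\subsection*{The iteration}
A composition $\pi=\pi_{w_1}\cdots\pi_{w_k}$ is a \emph{$k$-chart}; the identity is the $0$-chart. We call $\pi(Q)$ a \emph{$k$-cell} and $\pi(Q_{r_1})$ a \emph{$k$-core}. The $k$-cells are disjoint, and each $(k+1)$-cell lies in a $k$-core. Let $\cK$ be the set of points lying in cells of all generations. On $Q$ define
\[
U_k=\bp+E+\sum_{j<k}\ \sum_{j\text{-charts }\pi}a^j\,\Psi\circ\pi^{-1},\qquad U=\lim_kU_k.
\]
Then $U$ is continuous, and it is $C^3$ off $\cK$.

Put $\cT M=a^{-1}T^*MT$ and $M_k=\cT^kD^2U$. We have $\cT^n=\Lambda^{-1}$ and
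\begin{equation}\label{T}
(\cT M)^{ii}=\kappa^{-3}\ell\,M^{i+1,i+1}\quad(i<n),\qquad(\cT M)^{nn}=\kappa^{-1}\ell^{-1/3}M^{11}.
\end{equation}
Let $\pi$ be a $k$-chart and $C_\pi=\sum_{j=1}^k\cT^{k-j}C_{w_j}$. By \eqref{self} and induction, $a^{-k}U_k\circ\pi$ equals $\bp+E+\frac12\langle C_\pi\xi,\xi\rangle$ on $Q$, up to an affine function. Hence
\begin{equation}\label{Mk}
M_k(\pi\xi)=D^2W(\xi)+C_\pi\qquad\text{if $\xi\in Q$ and $\pi\xi$ lies in no $(k+1)$-core.}
\end{equation}
For two $k$-charts the matrix $C_\pi-C_{\tilde\pi}$ is block diagonal, with blocks in the range of $J$. It takes $n-1$ applications of $\cT$ to move the last block to the first place. Therefore
\begin{equation}\label{hist}
(C_\pi-C_{\tilde\pi})^{11}=\eps_1J(0,\tau,(\tau,0)),\qquad|\tau|=O(\ell^{n-4/3})=o(\ell).
\end{equation}

We also claim that for $k\ge1$, $X\in Q$ and $i<n$,
\begin{equation}\label{star}
(\cT^kD^2U_k(X))^{ii}=tD^2S(y^i)+o(1).
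\end{equation}
Here $t=\chi_2(\xi)$ and $y^i=(\xi^{i+1}-[\xi^{i+1}])/\ell$ if $X$ is the image of $\xi\in Q$ under a $(k-1)$-chart. Otherwise $t=0$.

Indeed, the term of generation $k-1$ contributes $tD^2S(y^i)+O(\ell/s)$. For $k=1$ the function $\bp+E$ contributes $O(\ell)$. The remaining terms have the form $\cT^jM$ with $j\ge2$, where $M^{11}=O(1)$ and $M=O(1/\ell)$. By \eqref{T} and induction, for $1\le j\le n$ the first block of $\cT^jM$ is $O(1)$ and all its diagonal blocks are $O(\ell^{-1/3})$. So $(\cT^{j+1}M)^{ii}=O(\ell^{2/3})$ for $i<n$. Since $\cT^n=\Lambda^{-1}$, the sum over $j\ge2$ is $o(1)$, which proves \eqref{star}. At the center of a $k$-cell it gives
\begin{equation}\label{CA}
C_\pi^{ii}=A+o(1)\qquad(i<n,\ k\ge1).
\end{equation}

\begin{lemma}\label{same}
Let $\pi,\tilde\pi$ be $k$-charts, let $\xi,\tilde\xi\in Q$, and put $\Delta=D^2W(\xi)-D^2W(\tilde\xi)+C_\pi-C_{\tilde\pi}$. Let $B$ be an admissible matrix of the appropriate size.

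{\rm(i)} If $\xi,\tilde\xi\notin B_{r_2}$, then $\lambda_+(\Delta+B)\ge c(|\xi-\tilde\xi|+\|B\|)$.

{\rm(ii)} If $\xi,\tilde\xi\in Q_{r_1/2}$, then $\lambda_+(\Delta^{11}+B)\ge c(|x-\tilde x|+\eps_1|z-\tilde z|+\|B\|)$.

{\rm(iii)} In all cases $\iota(\Delta)\ge c_*|\xi-\tilde\xi|$ and $\|\Delta\|\le N_*\iota(\Delta)$.
\end{lemma}

\begin{proof}
(i) Here $W=W_1$. By \eqref{W1}, $\Delta$ differs by at most $N\eps_1|\xi-\tilde\xi|$ from $Z=D^2\bp(\xi-\tilde\xi)+C_\pi-C_{\tilde\pi}$. This matrix has zero diagonal, and $\|Z\|\ge c|\xi-\tilde\xi|$ by orthogonality. Now use \eqref{adm}.

(ii) On $Q_{r_1/2}$ we have
\begin{equation}\label{xx}
D_x^2W=D^2p(x)+\eps_1J(r_1,z,\chi_2Y)+\cE,
\end{equation}
where $\cE$ collects the terms in which $\chi_2$ is differentiated. The function $R_0=q[0,0,Y]-\sum_{i\ge2}p(\xi^i)$ satisfies
\[
|R_0|\le N|\xi|^3,\qquad|DR_0|\le N|\xi|^2,\qquad|DD_xR_0|\le N|\xi|.
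\]
The function $\Sigma$ is independent of $x$ and bounded in $C^1$. So $|D\cE|\le N\eta$ once $\kappa$ is small. By \eqref{hist}, $\Delta^{11}$ differs by at most $N\eta|\xi-\tilde\xi|$ from
\[
D^2p(x-\tilde x)+\eps_1J\big(0,\ z-\tilde z+\tau,\ \chi_2(\xi)Y(z)-\chi_2(\tilde\xi)Y(\tilde z)+(\tau,0)\big).
\]
Let $t$ be the value of $\chi_2$ at whichever of $\xi,\tilde\xi$ has the larger norm. If, say, $0<|\tilde\xi|\le|\xi|$, then
\[
|Y(\tilde z)|\,|\chi_2(\xi)-\chi_2(\tilde\xi)|\le N\eta|\tilde\xi|\ln(|\xi|/|\tilde\xi|)\le N\eta|\xi-\tilde\xi|.
\]
So, with an error of the same size, both values of $\chi_2$ can be replaced by $t$. Call the resulting matrix $Z$. We claim that
\[
|z-\tilde z+\tau|+|t(Y(z)-Y(\tilde z))+(\tau,0)|\ge c|z-\tilde z|.
\]
This is clear if $|z-\tilde z|\ge2|\tau|$. Otherwise $|z-\tilde z|\le s/2$. Then the exponential components of $Y$ make the left side at least $ct|z-\tilde z|$, and the linear components make it at least $(1-t)|z-\tilde z|$. The claim follows.

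Thus $Z\in\cZ$ and $\|Z\|\ge c(|x-\tilde x|+\eps_1|z-\tilde z|)$. Since $\eta$ is much smaller than $\eps_1$, \eqref{adm} gives (ii).

(iii) Interchanging the two points changes the sign of $\Delta$. So the first inequality remains to be proved only for $\xi\in B_{r_2}$, $\tilde\xi\notin Q_{r_1/2}$. By \eqref{xx},
\begin{equation}\label{inner}
\|D_x^2W(\xi)-\eps_1J(r_1,0,0)\|\le Nr_2\qquad(\xi\in B_{r_2}).
\end{equation}
If $|\tilde x|_\infty>r_1/2$, put $Z=-D^2p(\tilde x)$. Otherwise $|\tilde z|>r_1/2$ and the $x$-derivatives of $\chi_1$ vanish at $\tilde\xi$. In that case put
\[
Z=\eps_1J((1-t)r_1,-t\tilde z,0)-D^2p(\tilde x),\qquad t=\chi_1(\tilde\xi).
\]
Since $D_x^2E=D^2G(x)+o(1)$, in both cases
\[
\|\Delta^{11}-Z\|\le N\eps_1|\tilde x|+Nr_2+o(1),\qquad\iota(Z)\ge c(|\tilde x|+\eps_1r_1).
\]
Hence $\iota(\Delta)\ge c\eps_1r_1$, which proves the first inequality.

The matrix $C=C_\pi-C_{\tilde\pi}$ is traceless and $\|\Delta-C\|\le N_*|\xi-\tilde\xi|$. Therefore $\|\Delta\|\le d\,\iota(\Delta)+N_*|\xi-\tilde\xi|\le N_*\iota(\Delta)$.
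\end{proof}

\begin{lemma}\label{cross}
Let $\pi$ be a $k$-chart, $k\ge1$. Let $X=\pi\xi$, $\xi\in Q_{8r_1}$, lie in no $(k+1)$-core, and let $\tilde X\in Q$ lie in no $k$-cell. Then $\iota(M_k(X)-M_k(\tilde X))\ge c_*$.
\end{lemma}

\begin{proof}
The blocks $M_k(\tilde X)^{ii}$, $i<n$, are given by \eqref{star}. If $\xi\in B_{r_2}$, the assertion follows by looking at the first block and using \eqref{Mk}, \eqref{CA}, \eqref{inner} and \eqref{S2}.

Let $\xi\notin B_{r_2}$. Then $\|D^2W(\xi)\|+\|D^2\Psi(\xi)\|\le Nr_1$, and so $\|M_k(X)^{ii}-A\|\le c_S/2$ for $i<n$. By \eqref{S1} we are done unless, at $\tilde X$, we have $t>0$ and $|y^i|_\infty<1$ for all $i<n$.

In this remaining case $\tilde X$ is the image under a $(k-1)$-chart of a point $(\tilde x,\tilde z)\in B_{r_2}$ with $|\tilde z-w|_\infty<\ell$ for some $w\in\Gamma^{d-m}$. Since $\tilde X$ is in no $k$-cell, $|\tilde x|>\kappa\ell^{1/3}$. The point $X$ is the image under a $(k-1)$-chart of a point $(x',z')\in Q_{2r_3}$ with $|x'|\le Nr_1\kappa\ell^{1/3}$. By \eqref{T}, the term of generation $k$ contributes $\kappa\ell^{1/3}(D^2\Psi(\xi))^{nn}$ to $M_{k-1}(X)^{11}$. So Lemma \ref{same}(ii), in generation $k-1$, gives
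\[
\iota(M_{k-1}(X)-M_{k-1}(\tilde X))\ge\kappa\ell^{1/3}(c-Nr_1)>0.
\]
It remains to apply $\cT$.
\end{proof}

\begin{theorem}\label{U}
{\rm(i)} For $X,\tilde X\in Q\setminus\cK$ and $k\ge0$, the matrix $\Delta=M_k(X)-M_k(\tilde X)$ satisfies $\|\Delta\|\le N_*\iota(\Delta)$.

{\rm(ii)} At points lying in a $k$-cell and in no $(k+1)$-cell,
\[
c_*\Lambda^{k/n}\le1+\|D^2U\|\le N_*\Lambda^{k/n},\qquad|D^3U|\le N_*(\Lambda/\rho)^{k/n}.
\]

{\rm(iii)} No $C^2$ function touches $U$ from above or from below at a point of $\cK$.
\end{theorem}

\begin{proof}
The upper bounds in (ii) follow by summing geometric series. For the lower bound let $k\ge2$. Apply Lemma \ref{cross} to the deepest core containing the point, with $\tilde X$ a vertex of $Q$.

Every $\cT^k$ is a positive multiple of one of $\cT^0,\dots,\cT^{n-1}$. So it suffices to prove (i) for one $k$, which may depend on the points. Take the largest $k$ such that a $k$-core contains one of them, or $k=0$ if there is none. If both points lie in $k$-cells, use \eqref{Mk} and Lemma \ref{same}(iii). Otherwise use Lemma \ref{cross} and the bound $\|\Delta\|\le N_*$ from (ii).

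To prove (iii), write $X\in\cK$ as $\pi\xi$, where $\pi$ is an $nj$-chart, $j\ge1$, and $\xi\in Q_{r_1}$. On $Q_{2r_1}$ the function $a^{-nj}U\circ\pi$ differs by at most $Nr_1^3+o(1)$ from a quadratic polynomial with Hessian $C_\pi$. Consider its second differences at $\xi$, with step $r_1$, along the extreme eigenvectors of $A$ in the first block. By \eqref{CA}, one is at least $c_Sr_1^2/2$ and the other at most $-c_Sr_1^2/2$. So $U$ has second difference quotients at $X$, with step $r_1\rho^j$, which are above $c_*\Lambda^j$ and below $-c_*\Lambda^j$. Let $j\to\infty$.
\end{proof}

\section{Two families of barriers}\label{s8}

Let $D=B_{1/2}$; we may assume $Q_{8r_1}\subset D$. The first barriers are larger at $0$ than on $\partial D$, although their Hessians have a positive eigenvalue outside deep cores.

\begin{lemma}\label{phi}
There are a number $\lambda=\ell^{-1/3+o(1)}$ and smooth functions $\phi_k$ on $Q$, $k\ge0$, such that:

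{\rm(i)} $\phi_k(0)-\max_{\partial D}\phi_k\ge1/4$;

{\rm(ii)} $\|D^2\phi_k\|\le N_*\lambda^k$ in the $nk$-cells;

{\rm(iii)} if $X\in D$ lies in no $nk$-core, then for some $j\le k$ we have at $X$
\[
\lambda_+(D^2\phi_k)\ge\lambda^j/2,\qquad\|D^2\phi_k\|\le N_*\lambda^j,\qquad c_*\Lambda^j\le1+\|D^2U\|\le N_*\Lambda^j.
\]
\end{lemma}

\begin{proof}
The $n$-cells are disjoint cubes of side $2\rho$ with centers $\sum_{j<n}T^j(0,w_{j+1})$. Each coordinate of a center involves $n-1$ entries of the vectors $w_j$, and different coordinates involve different entries. So the centers form a product $\Gamma_1\times\dots\times\Gamma_d$. Each $\Gamma_i$ is symmetric about $0$ and consists of $\nu=(\#\Gamma)^{n-1}$ points, more than $2\rho$ apart.

Take an even $\theta_+\in C_0^\infty(-1,1)$ with $0\le\theta_+\le1$ and $\theta_+=1$ on $[-1/2,1/2]$. Take an even $\theta_-\in C_0^\infty(-r_1,r_1)$ with $\theta_-\ge0$ and $\int\theta_-=3$. Put $\theta=\theta_+-\theta_-$, so that $\int\theta\in[-2,-1]$. Put
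\[
\lambda=\frac6{\nu\rho\,|\int\theta|}=\ell^{-1/3+o(1)}.
\]
The function $2\theta_-(t)+\lambda\sum_{e\in\Gamma_i}\theta((t-e)/\rho)$ is even, has zero integral, and has $L_1$ norm at most $N$. Hence it equals $h_i''$, where $h_i\in C_0^\infty(-r_1,r_1)$ and $|h_i|\le Nr_1$. Let $f$ be even with $f(0)=0$ and $f''=\theta$. Define
\begin{gather*}
\phi_0=\sum_if(\xi_i),\qquad\Xi=\prod_i\chi(2\xi_i)\cdot\sum_ih_i(\xi_i),\\
\phi_k=\phi_0+\sum_{j<k}\ \sum_{nj\text{-charts }\pi}(\lambda\rho^2)^j\,\Xi\circ\pi^{-1}.
\end{gather*}
For $|t|\le1/2$ we have $f(t)\le-|t|+2r_1$. Also $|\phi_k-\phi_0|\le Nr_1$. This gives (i).

On $Q_{1/4}$ the matrix $D^2(\phi_0+\Xi)$ is diagonal, with entries
\begin{equation}\label{diag}
1+\theta_-(\xi_i)+\lambda\sum_{e\in\Gamma_i}\theta((\xi_i-e)/\rho).
\end{equation}
By induction, for an $nj$-chart $\pi$ and $\xi\in Q$, we get $D^2\phi_j(\pi\xi)=\lambda^jD^2\phi_0(\xi)+R$, where $0\le R\le N_*\lambda^jI$. This gives (ii).

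For (iii) take the largest $j\le k$ such that $X=\pi\xi$ with $\pi$ an $nj$-chart and $\xi\in Q_{1/2}$. The bounds on $D^2U$ follow from Theorem \ref{U}(ii). If $j=k$, then $r_1<|\xi_i|\le1/2$ for some $i$, and $D_{ii}\phi_0(\xi)=1$.

If $j<k$, then $D^2\phi_k(X)=\lambda^jD^2(\phi_0+\Xi)(\xi)+R$. When $|\xi_i|>1/4$ for some $i$, the function $h_i$ vanishes near $\xi_i$, so $D_{ii}(\phi_0+\Xi)\ge1-Nr_1$. Otherwise, by the maximality of $j$, some $\xi_i$ is farther than $\rho/2$ from $\Gamma_i$. The entry \eqref{diag} is then at least $1$.
\end{proof}

\begin{lemma}\label{robust}
Let $\pi$ be a $k$-chart, $X=\pi\xi$ and $B\in\bS$. Suppose that either

{\rm(a)} $\xi\in Q_{8r_1}\setminus B_{2r_2}$ and $B$ is admissible, or

{\rm(b)} $\xi\in Q_{r_1/4}\setminus\bigcup_w\pi_w(Q_{2r_1})$, $B^{11}$ is admissible, and $\|B\|\le\ell^{-3}\|B^{11}\|$.

\noindent If $\|B\|\le c_*$ with a sufficiently small $c_*$, then for all $\tilde X\in Q\setminus\cK$
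\[
\|\Delta\|+\|B\|\le N_*\lambda_+(\Delta+B),\qquad\text{where }\Delta=M_k(X)-M_k(\tilde X).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{U}(i),
\begin{equation}\label{far}
\lambda_+(\Delta+B)\ge c_*\|\Delta\|-\|B\|.
\end{equation}
Suppose first that $\tilde X=\tilde\pi\tilde\xi$ for a $k$-chart $\tilde\pi$, that $|\xi-\tilde\xi|\le r_2$, and that $\tilde X$ lies in no $(k+1)$-core. Lemma \ref{same}(i) or (ii) gives $\lambda_+(\Delta+B)\ge c_*\|B\|$. With \eqref{far} this proves the assertion.

For all other $\tilde X$ we show that $\|\Delta\|\ge c_*$, so that \eqref{far} suffices. If $\tilde X$ is in a $k$-cell and in no $(k+1)$-core, use Lemma \ref{same}(iii). If it is in no $k$-cell, use Lemma \ref{cross}. Otherwise the deepest core containing $\tilde X$ has generation $j>k$. If $X$ is in no $j$-cell, use Lemma \ref{cross} in generation $j$ with the points interchanged. If $X$ is in a $j$-cell, then $j=k+1$ and the chart coordinates of the two points differ by at least $r_1$, so Lemma \ref{same}(iii) applies. In these last two cases $\|\cT^{j-k}\Delta\|\ge c_*$. Since the powers of $\cT$ are bounded, $\|\Delta\|\ge c_*$.
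\end{proof}

For any $N_*$, all small $\delta_0$ have the property that $\cM_{\delta_0}(M)\ge\lambda_+(M)$ whenever $\|M\|\le N_*\lambda_+(M)$. Fix $\delta_0$ so that this applies to the differences $D^2U(X)-D^2U(\tilde X)$, to the matrices $D^2\phi_k(X)$ in Lemma \ref{phi}(iii), and to the matrices $\cT^{-k}(\Delta+B)$ in Lemma \ref{robust}. Put $\delta=\delta_0/2$ and
\begin{equation}\label{F}
F(M)=\inf_{\tilde X\in Q\setminus\cK}\cM_{\delta_0}(M-D^2U(\tilde X)).
\end{equation}
Then $F(D^2U)=0$ off $\cK$. Hence $F$ is finite and Lipschitz, with gradient in $\bS_{\delta_0}$. By Theorem \ref{U}(iii), $U$ is a viscosity solution of $F=0$. In the situation of Lemma \ref{robust},
\begin{equation}\label{strict}
F(D^2U(X)+\cT^{-k}B)>0\qquad\text{if }B\ne0.
\end{equation}

The second family of barriers carries a gain from a deep cell to its ancestors, with a loss per generation that does not depend on $\ell$.

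\begin{lemma}\label{lift}
There is $\kappa_1\in(0,1)$, depending only on $d,r_1,r_2$, with the following property. Define $\vartheta'$ by $(\kappa_1a)^n=\Lambda^{-\vartheta'}$. Let $\pi_0$ be an $nk$-chart and $K\ge1$. Let $V\in W^2_p$, $p>d$, satisfy
\[
V\ge U,\qquad F(D^2V)\le0,\qquad\cM_\delta(D^2V)\le K\quad\text{in }\pi_0(Q_{8r_1}).
\]
Then $V-U\ge c_*(K+\Lambda^k)^{-\vartheta'}$ in $\pi_0(Q_{6r_1})$.
\end{lemma}

\begin{proof}
Let $\pi$ be a $j$-chart beginning with $\pi_0$, and let $u_\pi=(V-U)\circ\pi$. Put $\mathcal A=Q_{6r_1}\setminus B_{3r_2}$. Below $0<\mu\le c_*a^j$, with $c_*$ so small that Lemma \ref{robust} applies to $B=a^{-j}D^2\psi$ for the barriers $\psi$ of Steps 1 and 2. By \eqref{strict} and (F1), $u_\pi-\psi$ then has no interior minimum in the regions considered. Recall that $|y|^{1/2}\le\Theta(y)\le N|y|^{1/2}$.

\emph{Step 1. If $u_\pi\ge\mu/2$ on $\bar B_{\ell^2}(\xi^*)$ for some $\xi^*\in\mathcal A$, then $u_\pi\ge\kappa_1\mu$ on $Q_{6r_1}$.}

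In the annulus $\ell^2\le|\xi-\xi^*|\le r_2$ take $\psi=\frac\mu2(1-\Theta((\xi-\xi^*)/r_2))$. Case (a) applies, and $\psi\le u_\pi$ on the boundary. So $u_\pi\ge\mu/4$ on $B_{cr_2}(\xi^*)$. Repeat this along chains of points in the connected set $\mathcal A$. Their length depends only on $d,r_1,r_2$. We get $u_\pi\ge\kappa_1\mu$ on $\mathcal A$, in particular on $\partial Q_{6r_1}$. Comparing $V$ with the viscosity solution $U+\kappa_1\mu$ extends the bound to $Q_{6r_1}$.

\emph{Step 2. If $u_{\pi\pi_w}\ge\mu$ on $Q_{6r_1}$ for some $w$, then $u_\pi\ge\kappa_1\mu$ on $Q_{6r_1}$.}

Let $z^*=w+4r_1\ell e_1$, where $e_1$ is the first coordinate vector of $\bR^{d-m}$. In the region $r_1\kappa\ell^{1/3}\le|x|\le r_1/4$, $|z-z^*|\le r_1\ell$ take
\[
\psi=\mu\Big(1-\Theta(4x/r_1)-\frac{|z-z^*|^2}{r_1^2\ell^2}\Big).
\]
Case (b) applies. The part $|x|=r_1\kappa\ell^{1/3}$ of the boundary lies in $\pi_w(Q_{6r_1})$, where $u_\pi\ge\mu\ge\psi$. On the rest of the boundary $\psi\le0$. Hence $u_\pi\ge\psi$. Since $r_2/r_1$ is small, the hypothesis of Step 1 holds at $\xi^*=(x^*,z^*)$ with $|x^*|=4r_2$.

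\emph{Step 3.} Take the least $i$ with $\Lambda^i\ge N_*(K+\Lambda^k)$, where $N_*$ is large. Take an $ni$-chart $\pi$ beginning with $\pi_0$, and a point $\xi^*\in\mathcal A$. By Theorem \ref{U}(i),(ii) and the choice of $\delta_0$, we have $\cM_\delta(D^2U)\ge c_*\Lambda^i$ on $\pi(B_{r_2}(\xi^*))$. Let
\[
\psi=\mu(1-|\xi-\xi^*|^2/r_2^2),\qquad\mu=c'_*a^{ni},
\]
with $c'_*$ small. Then $\cM_\delta(D^2(U+\psi\circ\pi^{-1}))\ge c_*\Lambda^i/2>K$ on that set. So $u_\pi\ge\psi$ in $B_{r_2}(\xi^*)$. Now apply Step 1 once and Step 2 at most $ni$ times. This gives $u_{\pi_0}\ge c_*(\kappa_1a)^{ni}=c_*\Lambda^{-\vartheta'i}$ on $Q_{6r_1}$.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{s9}

Write $\rho=\Lambda^{-\vartheta}$ and $\lambda=\Lambda^\varsigma$. As $\ell\to0$,
\[
\vartheta\to\frac{n-2/3}{n-4/3},\qquad\vartheta'\to\frac n{n-4/3},\qquad\varsigma\to\frac{1/3}{n-4/3}.
\]
Taking $n$ large and then $\ell$ small, we make $\vartheta-1$, $\vartheta'-1$ and $\varsigma$ positive and as small as we wish. From now on $N_*,c_*$ may also depend on $\gamma$. Let $g=\bp+E$, so that $g=U$ on $\partial D$.

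\emph{The operator.} If $\gamma=1$, take $H=F$. If $\gamma<1$, put
\[
\omega=1-\frac{\vartheta\gamma}{1-\gamma},\qquad b(M)=\frac{\delta_0}{4(1+|\omega|)}(1+\|M\|)^\omega,
\]
and for $X\in\bar D$ let
\[
H(M,X)=\min\big\{\cM_\delta(M-D^2U(X)),\ F(M)+b(M)\big\}.
\]
The first entry is omitted if $X\in\cK$. Extend $H$ to all $X\in\bR^d$ by projecting $X$ on $\bar D$. Assumption \ref{as}(i) holds, and $F\le H\le F+b$.

To check Assumption \ref{as}(ii), fix $M$. Note that $\cM_\delta\ge\cM_{\delta_0}+(\delta_0/2)\|\cdot\|$. So, wherever the first entry does not exceed the second,
\[
\|M-D^2U(X)\|\le2b(M)/\delta_0\le(1+\|M\|)/2.
\]
By Theorem \ref{U}(ii), such points $X$ stay away from $\cK$ and satisfy $|D^3U(X)|\le N_*(1+\|M\|)^{1+\vartheta}$. Thus $H(M,\cdot)$ has Lipschitz constant at most $N_*(1+\|M\|)^{1+\vartheta}$ and oscillation at most $b(M)$. Since $\omega(1-\gamma)+\gamma(1+\vartheta)=1$, interpolation gives
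\[
|H(M,X)-H(M,X')|\le N_*|X-X'|^\gamma(1+\|M\|).
\]

For every $\gamma$ we have $H[U]=0$ off $\cK$. By Theorem \ref{U}(iii), $U$ is a viscosity solution of \eqref{eq}. If $\gamma\ge1/2$, then $v=U$ by Theorem \ref{th1}. From (F1), \eqref{P} and \eqref{C1} we get
\begin{equation}\label{vK}
v_K\ge U,\qquad F(D^2v_K)\le0,\qquad\cM_\delta(D^2v_K)\le N_*K\qquad(K\ge1).
\end{equation}
Lemma \ref{lift} with $k=0$ gives $v_K(0)-U(0)\ge c_*K^{-\vartheta'}$. This proves the theorem for $\gamma=1$.

\emph{The comparison for $\gamma<1$.} For $k\ge0$ put $\tau=\tau_0\min(1,\Lambda^{(\omega-\varsigma)k})$. We claim that there are $\tau_0,c_0>0$, independent of $k$ and $K$, with $\tau_0\le c_0$, such that
\begin{equation}\label{claim}
\tau(\lambda\rho^2)^k\le c_0\min(K^{-\vartheta'},\Lambda^{-\vartheta'k})\quad\Longrightarrow\quad v_K(0)-U(0)\ge\tau/4.
\end{equation}
Let $X_0$ be a minimum point of $v_K-U-\tau\phi_k$ in $\bar D$. By Lemma \ref{phi}(i) it suffices to show that $X_0\in\partial D$.

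Suppose $X_0\in D$ lies in no $nk$-core. Take $j$ from Lemma \ref{phi}(iii), and let $M=D^2(U+\tau\phi_k)(X_0)$. Then $H(M,X_0)\le0$ by (F1). On the other hand $\cM_\delta(\tau D^2\phi_k(X_0))>0$. Moreover $\tau\lambda^j\le\tau_0\Lambda^{\omega j}\le\tau_0\Lambda^j$. So for small $\tau_0$ the number $1+\|M\|$ is comparable to $\Lambda^j$, and
\[
F(M)+b(M)\ge(c_*-N_*\tau_0)\Lambda^{\omega j}>0.
\]
Thus $H(M,X_0)>0$, a contradiction.

Suppose $X_0$ lies in an $nk$-core $\pi_0(Q_{r_1})$. By Lemma \ref{phi}(ii), on $\pi_0(Q)$ the function $\tau\phi_k$ differs from its tangent plane at $X_0$ by at most $\sigma:=N_*\tau(\lambda\rho^2)^k$. Hence there is an affine function $l$ such that $V=v_K-l$ satisfies $V\ge U$ in $\pi_0(Q_{8r_1})$ and $V(X_0)-U(X_0)=\sigma$. By \eqref{vK} and Lemma \ref{lift}, $\sigma\ge c_*(K+\Lambda^k)^{-\vartheta'}$. For small $c_0$ this contradicts the hypothesis in \eqref{claim}. So \eqref{claim} holds.

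\emph{The case $\gamma<1/2$.} We can arrange that $\omega>\varsigma$ and $2\vartheta-\varsigma>\vartheta'$. Then $\tau=\tau_0$, and for each $K$ the hypothesis in \eqref{claim} holds for large $k$. So $\lim_Kv_K(0)\ge U(0)+\tau_0/4$. Thus $\lim_Kv_K$ and $U$ are different viscosity solutions of \eqref{eq}.

\emph{The case $1/2\le\gamma<1$.} Now $\omega<0$ and $\tau(\lambda\rho^2)^k=\tau_0\Lambda^{-(2\vartheta-\omega)k}$. We can arrange that $2\vartheta-\omega>\vartheta'$. Take the least $k\ge0$ with $\Lambda^{(2\vartheta-\omega)k}\ge K^{\vartheta'}$. Then \eqref{claim} gives
\[
v_K(0)-v(0)\ge c_*K^{-e},\qquad e=\frac{\vartheta'(\varsigma-\omega)}{2\vartheta-\omega}.
\]
As $\vartheta,\vartheta'\to1$ and $\varsigma\to0$, we have $\omega\to(1-2\gamma)/(1-\gamma)$ and $e\to2\gamma-1$. So we can make $e\le2\gamma-1+\eps$, which completes the proof. \qed

\end{document}
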